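\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,enumitem,hyperref}

\title[Profinitely isomorphic rank one lattices]{On profinitely isomorphic lattices in quaternionic and octonionic hyperbolic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40, 20E18, 14G35}
\keywords{profinite rigidity, lattices, Galois cohomology, Shimura varieties}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}^f}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
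\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\begin{abstract}
We show that each of the Lie groups \(\Sp(n,1)\), \(n \ge 2\), and \(F_{4(-20)}\) contains arbitrarily large finite families of pairwise noncommensurable cocompact lattices with isomorphic profinite completions. We also determine exactly which lattices in these groups are profinitely solitary. The congruence subgroup property is not assumed. Instead we prove that the profinite completion is unchanged when the noncompact real place of the defining algebraic group is moved by a Galois cohomological twist.
\end{abstract}

\maketitle

\section{Introduction}

Do the finite quotients of a lattice in a simple Lie group \(G\) distinguish it from all other lattices in \(G\)? For \(G\) of real rank one, this question was raised by A.\,Reid~\cite{Reid}. The answer is yes for \(\operatorname{PSL}_2(\R)\) by Bridson--Conder--Reid~\cite{BCR}. It is also yes for \(\operatorname{PSL}_2(\C)\) by recent work of X.\,Xu~\cite{Xu}, see also~\cite{Hou}. Negative answers come from two sources. For \(\operatorname{PU}(n,1)\) with \(n \ge 2\), M.\,Stover~\cite{Stover} used Galois conjugate Shimura varieties, following Serre~\cite{Serre} and Milne--Suh~\cite{MilneSuh}. In higher rank, one uses the \emph{congruence subgroup property} (CSP), as in~\cite{Aka, KKrigidity}.

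The two remaining families with property (T) fall between these methods. Quaternionic hyperbolic spaces and the octonionic hyperbolic plane are not Hermitian, so their quotients are not Shimura varieties, and the higher rank proofs of CSP do not apply to them. Reid expected that CSP would lead to counterexamples, and Kammeyer--Kionke~\cite{KKadelic} confirmed this implication for \(F_{4(-20)}\). We settle both cases unconditionally. Throughout the paper,
\[ G = \Sp(n,1) \text{ with } n \ge 2 \qquad \text{or} \qquad G = F_{4(-20)}, \]
and ``commensurable'' means abstractly commensurable.

\begin{theorem} \label{thm:nonrigid}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=8mm]
\item For every \(r\), there exist \(r\) torsion-free cocompact lattices in \(G\) which are pairwise noncommensurable and have isomorphic profinite completions.
\item Every cocompact lattice in \(G\) has a finite index subgroup \(\Lambda\) such that \(\widehat{\Lambda} \cong \widehat{\Lambda'}\) for some lattice \(\Lambda' \le G\) with \(\Lambda' \not\cong \Lambda\).
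\end{enumerate}
\end{theorem}

This leaves Reid's question open only for real hyperbolic spaces of dimension at least four. In fact, we can say precisely which commensurability classes in \(G\) are detected by finite quotients. The first notion below is due to Kammeyer--Kionke.

\begin{definition*}
A lattice \(\Gamma \le G\) is \emph{profinitely solitary} if it is commensurable with each lattice in \(G\) whose profinite completion is commensurable with \(\widehat{\Gamma}\). An \emph{admissible triple} \((k,v,\bG)\) consists of a totally real number field \(k\), an embedding \(v \colon k \to \R\), and a simply connected absolutely almost simple \(k\)-group \(\bG\) with \(\bG(k_v) \cong G\) which is compact at all other real places.
\end{definition*}

By Corlette~\cite{Corlette} and Gromov--Schoen~\cite{GromovSchoen}, every lattice in \(G\) is commensurable with the arithmetic subgroups of an admissible triple. We say that the triple \emph{defines} the lattice. Let \(R(\bG)\) be the set of finite places of \(k\) at which \(\bG\) does not split. It is empty in type \(F_4\).

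\begin{theorem} \label{thm:solitary}
A lattice in \(G\) defined by \((k,v,\bG)\) is profinitely solitary if and only if \(k/\Q\) is Galois and \(R(\bG)\) is invariant under \(\operatorname{Gal}(k/\Q)\).
\end{theorem}

Both theorems follow from our main result. Call a compact open subgroup of \(\bG(\Af_k)\) \emph{small} if its projection to \(\bG(k_w)\) is torsion-free for some finite place \(w\).

\begin{theorem} \label{thm:main}
Let \((k,v,\bG)\) be admissible and let \(v' \neq v\) be another real embedding of \(k\). There exist an admissible triple \((k,v',\bG')\) and an isomorphism \(\bG \times_k \Af_k \cong \bG' \times_k \Af_k\) with the following property. For every small subgroup \(C \le \bG(\Af_k) = \bG'(\Af_k)\), the lattices
\[ \Gamma = \bG(k) \cap C \qquad \text{and} \qquad \Gamma' = \bG'(k) \cap C \]
admit an isomorphism \(\widehat{\Gamma} \cong \widehat{\Gamma'}\) which commutes with the projections to \(C\).
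\end{theorem}

In particular, the congruence kernels of \(\bG\) and \(\bG'\) are isomorphic, whether they are finite or not.

\medskip
We describe the method. The starting point is the idea behind Kammeyer's paper~\cite{Kammeyer} and its predecessors~\cite{KKrigidity, KKadelic}. A Galois cohomology class which is trivial at all finite places changes the real forms of an algebraic group but not its finite adele points. In those papers, CSP then identifies the profinite completions. We replace this step by two others.

First, we present \(\bG(k)\) by a totally compact subgroup and by unitary subgroups of signature \((1,1)\) and \((2,1)\), all of which contain one circle group \(\bT\) (Theorem~\ref{thm:presentation}). So an action of \(\Gamma\) on a finite set amounts to a compatible system of finite coverings of Shimura curves and surfaces. Second, we conjugate all these coverings by one automorphism of \(\C\). By the theorem of Langlands, Milne--Shih, and Borovoi on conjugate Shimura varieties, this twists all the unitary groups by the same class in \(H^1(k,\bT)\). The twisted groups fit together to a presentation of \(\bG'(k)\).

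The presentation is modeled on the Curtis--Tits and Phan theorems and on Borovoi's version for compact Lie groups~\cite{Borovoi}. Its proof adapts Tits' contraction of a spherical building towards a chamber in general position, see~\cite{AB}. The balls we use are the horizontal subvarieties of period domains familiar from Carlson--Toledo~\cite{CarlsonToledo}. Passing to small Shimura subvarieties through a special point also occurs in the Borovoi--Milne proof of Langlands' conjecture~\cite{Milne83}.

The theorems are proved in the order in which they are stated, one per section. Sections~\ref{sec:nonrigid} and~\ref{sec:solitary} assume Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:nonrigid}} \label{sec:nonrigid}

We recall three standard facts. For every totally real \(k\) and every \(v\), an admissible triple \((k,v,\bG)\) exists~\cite{BorelHarder}. Its lattices are cocompact if and only if \(k \neq \Q\), because the Hasse principle shows that the \(\Q\)-forms of \(G\) are \(\Q\)-isotropic. Finally, Mostow--Prasad rigidity and \cite[Proposition~2.5 and Lemma~2.6]{PrasadRapinchuk} give the following criterion.
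\begin{enumerate}[label=(\(\dagger\)),leftmargin=9mm]
\item The traces \(\tr \Ad \lambda\) of the elements of an arithmetic subgroup of \(\bG(k)\) generate \(k\). Two admissible triples \((k,v,\bG)\) and \((l,u,\mathbf{H})\) define commensurable lattices if and only if there is an isomorphism \(s \colon k \to l\) with \(u \circ s = v\) over which \(\bG \cong \mathbf{H}\).
\end{enumerate}

For (i), choose a totally real field \(k\) of degree \(d \ge \max(r,3)\) whose Galois closure has group \(S_d\). Then \(k\) has no nontrivial automorphism. Fix an admissible triple \((k,v,\bG)\) and a small subgroup \(C\). Applying Theorem~\ref{thm:main} to each \(v' \neq v\) gives, together with \(\Gamma\), a family of \(d\) torsion-free cocompact lattices with profinite completion \(\widehat{\Gamma}\). By~(\(\dagger\)), no two of them are commensurable.

For (ii), let \((k,v,\bG)\) define the given lattice. Since \(k \neq \Q\), we can choose \(v' \neq v\) and obtain \(\Phi \colon \widehat{\Gamma} \to \widehat{\Gamma'}\) from Theorem~\ref{thm:main}. We may replace the given lattice by a finite index subgroup \(\Lambda_0 \le \Gamma\). For \(\Lambda \le \Lambda_0\) of finite index, set \(\Lambda' = \Gamma' \cap \Phi(\widehat{\Lambda})\). Then \(\widehat{\Lambda} \cong \widehat{\Lambda'}\), and the two groups have the same closure in \(C\). Hence the algebraic integers \(\tr \Ad \lambda - \dim \bG\) generate the same ideal \(I\) of \(k\), whether \(\lambda\) runs through \(\Lambda\) or through \(\Lambda'\).

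Let \(\mathfrak{p}\) be a prime of \(k\) over a totally split prime \(p\). Let \(\Lambda\) be the intersection of \(\Lambda_0\) with a compact open subgroup of \(\bG(k_\mathfrak{p})\). As this subgroup shrinks, the valuation of \(I\) at \(\mathfrak{p}\) tends to infinity. The valuations at the other primes over \(p\) stay bounded, because the closure of \(\Lambda_0\) in \(C\) is open by strong approximation. So we can arrange that \(\mathfrak{p}\) is the unique prime over \(p\) at which \(I\) has the largest valuation.

Suppose \(\lambda \mapsto \lambda'\) were an isomorphism \(\Lambda \to \Lambda'\). Mostow rigidity gives \(v(\tr \Ad \lambda) = v'(\tr \Ad \lambda')\). By~(\(\dagger\)), we have \(v(k) = v'(k)\), so \(s = v'^{-1} \circ v\) is a nontrivial automorphism of \(k\) with \(s(I) = I\). Then \(s\) fixes \(\mathfrak{p}\), which is impossible as \(k_\mathfrak{p} = \Q_p\). \qed

\section{Proof of Theorem~\ref{thm:solitary}} \label{sec:solitary}

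Suppose the lattice is profinitely solitary. For each \(v' \neq v\), the triple \((k,v',\bG')\) from Theorem~\ref{thm:main} must then define commensurable lattices. By~(\(\dagger\)), there is \(s \in \operatorname{Aut}(k)\) with \(v' \circ s = v\) and \(s(R(\bG)) = R(\bG')\). Moreover \(R(\bG') = R(\bG)\), since the two groups agree at all finite places. As \(v'\) was arbitrary, \(k\) is Galois and \(R(\bG)\) is invariant.

Conversely, assume these two conditions, and let \((l,u,\mathbf{H})\) define a lattice with commensurable profinite completion. Lattices in \(G\) are superrigid~\cite{Corlette, GromovSchoen}. So adelic superrigidity~\cite[Theorems~3.2 and~3.4]{KKadelic} provides an isomorphism of topological rings \(\Af_k \cong \Af_l\) over which \(\bG\) and \(\mathbf{H}\) become isomorphic. Thus \(l\) is arithmetically equivalent to the Galois field \(k\), and therefore isomorphic to it~\cite{Perlis}. We identify \(l\) with \(k\) so that \(u = v\).

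The adelic isomorphism now permutes the places over each rational prime, and it takes \(R(\bG)\) to \(R(\mathbf{H})\). By invariance, \(R(\bG)\) contains all places over a given prime or none. Hence \(R(\mathbf{H}) = R(\bG)\). Over a \(p\)-adic field, there is one nonsplit form of type \(C_{n+1}\) and none of type \(F_4\). So \(\bG\) and \(\mathbf{H}\) are isomorphic at every place. They are \(k\)-isomorphic by the Hasse principle for adjoint groups~\cite[Theorem~6.22]{PlatonovRapinchuk}. \qed

\section{Proof of Theorem~\ref{thm:main}} \label{sec:main}

We first set up the presentation of \(\bG(k)\). Since \(k \neq \Q\), the group \(\bG\) is compact at some place, so it is \(k\)-anisotropic. It splits over a totally imaginary quadratic extension \(K/k\). In type \(C_{n+1}\), take a quadratic subfield of the underlying totally definite quaternion algebra. In type \(F_4\), any such \(K\) will do by the Hasse principle. We denote the nontrivial automorphism of \(K/k\) by a bar and extend \(v\) to \(\tau \colon K \to \C\).

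If \(\bB\) is a Borel \(K\)-subgroup, then \(\bB \cap \overline{\bB}\) is defined over \(k\). By anisotropy it has no unipotent radical, so it is a maximal torus. As the Dynkin diagram has no symmetries, conjugation acts on its characters by \(-1\).

The Dynkin diagram is a path. Starting at the end with the short root, call the first three simple roots \(\alpha, \beta, \gamma\). Then \(\{\alpha,\beta\}\) has type \(A_2\). The set \(\{\alpha,\beta,\gamma\}\) has type \(A_3\) for \(\Sp(n,1)\) with \(n \ge 3\), and type \(C_3\) otherwise. The fundamental coweight \(\mu\) dual to \(\alpha\) is a coroot in both families. It defines a \(k\)-embedding into \(\bB \cap \overline{\bB}\) of the norm one torus \(\bT\) of \(K/k\).

In the Vogan diagram of \(G\), the only painted node is \(\alpha\), see~\cite[Section~VI.10]{Knapp}. So there is a complex Borel subgroup containing a compact maximal torus of \(G\) for which \(\Ad \mu(-1)\) is a Cartan involution. Its \(G\)-orbit in the flag manifold is open, and \(\tau(K)\) is dense in \(\C\). We can therefore fix a Borel \(K\)-subgroup \(\bB\) such that
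\begin{enumerate}[label=(\(\ast\)),leftmargin=9mm]
\item \(\Ad \mu(-1)\) is a Cartan involution of \(\bG\) at the place \(\tau|_k\), and \(\bG\) is compact at all other real places.
\end{enumerate}
Let \(\bL\) be the centralizer of \(\bT\). By~(\(\ast\)), it is compact at all real places.

Let \(V\) be the irreducible \(K\)-representation whose highest weight \(\varpi\) is the fundamental weight of \(\alpha\). It has dimension \(2n+2\) or \(26\). Let \(e\) be a highest weight vector. The weight spaces of \(\varpi\), \(\varpi - \alpha\), \(\varpi - \alpha - \beta\) successively span a flag \(Ke = V_1 \subset V_2 \subset V_3\). We call the \(\bG(K)\)-translates of these three subspaces \emph{points}, \emph{lines}, and \emph{planes}, and we use the same words over \(\C\). Their stabilizers are the maximal parabolic subgroups of type \(\alpha\), \(\beta\), \(\gamma\). So they are vertices of the spherical building of \(\bG\) over \(K\), and incidence is inclusion. The stabilizer of \(Ke\) in \(\bG(k)\) is \(\bL(k)\).

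Since \(V\) is self-dual, it carries a \(\bG\)-invariant Hermitian form \(f\), unique up to \(k^\times\). We scale \(f\) so that it is positive definite at the compact places and \(a = f(e,e)\) is negative at \(v\). By~(\(\ast\)), the form \(f(\mu(-1)\,\cdot\,,\cdot)\) is definite at \(v\). So \(f\) is positive at \(v\) on the sum \(V^1\) of the weight spaces on which \(\mu\) has weight \(\langle \varpi, \mu \rangle - 1\). Every line or plane through \(Ke\) is an \(\bL\)-translate of \(V_2\) or \(V_3\) and thus lies in \(Ke \oplus V^1\). Hence it has signature \((1,1)\) or \((2,1)\) at \(v\). The same holds for complex lines and planes through \(\C e\).

Let \(\mathcal{W}\) be the set of lines and planes over \(K\) which contain \(Ke\). For \(W \in \mathcal{W}\) with stabilizer \(\bP_W\), the group \(\bP_W \cap \overline{\bP_W}\) is a Levi subgroup of \(\bP_W\) which is defined over \(k\) and contains \(\bT\). Exactly one of its simple factors acts nontrivially on \(W\). For any chamber containing \(Ke\) and \(W\), it is the factor with simple roots \(\{\alpha\}\) or \(\{\alpha,\beta\}\). It is \(k\)-isomorphic to \(\SU(W,f)\), and we set
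\[ \bM_W = \bT \cdot \SU(W,f) \subset \bG. \]
If \(g \in \bL(k)\) and \(gW_1 \subset W_2\), then \(g \bM_{W_1} g^{-1} \subset \bM_{W_2}\).

\begin{theorem} \label{thm:presentation}
Assume \((\ast)\). Then \(\bG(k)\) is the quotient of the free product of \(\bL(k)\) and the groups \(\bM_W(k)\), \(W \in \mathcal{W}\), by the following relations. Here \(\iota_L\) and \(\iota_W\) denote the inclusions of the free factors.
\begin{enumerate}[label=\textup{(R\arabic*)},leftmargin=12mm]
\item \(\iota_W(m) = \iota_L(m)\) for \(m \in \bM_W(k) \cap \bL(k)\).
\item \(\iota_L(g)\,\iota_{W_1}(m)\,\iota_L(g)^{-1} = \iota_{W_2}(gmg^{-1})\) for \(g \in \bL(k)\), \(gW_1 \subset W_2\), and \(m \in \bM_{W_1}(k)\).
\end{enumerate}
\end{theorem}

We postpone the proof to Section~\ref{sec:presentation} and construct \(\bG'\). Let \(h\) be the homomorphism from Deligne's torus to \((\Res_{k/\Q} \bT)_\R\) which is \(z \mapsto z/\overline{z}\) at \(v\), with respect to \(\tau\), and trivial at the other places. Let \(X_W\) be the conjugacy class of \(h\) under \(\bM_W(k \otimes \R)\). It is the ball of negative points in \(W \otimes_\tau \C\).

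The pair \((\Res_{k/\Q} \bM_W, X_W)\) is a Shimura datum with special point \(h\). Indeed, \(\mu\) takes only the values \(0, \pm 1\) on the roots of \(\bM_W\). The element \(h(i)\) induces a Cartan involution by~(\(\ast\)). The adjoint group is \(\Q\)-simple and not compact.

Choose \(\sigma \in \operatorname{Aut}(\C)\) with \(\sigma \circ v = v'\). Let \(h'\) be defined like \(h\) with \(\sigma \circ \tau\) in place of \(\tau\). Its Hodge cocharacter is the \(\sigma\)-conjugate of the Hodge cocharacter of \(h\). Since \(K\) is a CM field, \(h\) is induced by a \(\Q\)-homomorphism from the Serre group to \(\Res_{k/\Q} \bT\). The Taniyama group attaches to \(\sigma\) a torsor under the Serre group with a finite adelic point. Pushing it out, we obtain a \(\bT\)-torsor over \(k\) with an \(\Af_k\)-point. \emph{This torsor does not depend on \(W\).}

For a \(k\)-subgroup \(\mathbf{H} \subset \bG\) normalized by \(\bT\), let \(\mathbf{H}'\) be its twist by this torsor. The adelic point gives isomorphisms \(\mathbf{H} \times_k \Af_k \cong \mathbf{H}' \times_k \Af_k\) which are compatible with inclusions. We have \(\bL' = \bL\), and on this group the adelic isomorphism is the identity.

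We now quote Langlands' conjugation theorem \cite[Section~II.4, Theorem~II.4.2]{Milne90}, proved in \cite{MilneShih, Milne83}. Let \(X'_W\) be the conjugacy class of \(h'\) under \(\bM'_W(k \otimes \R)\). The theorem states that \((\Res_{k/\Q} \bM'_W, X'_W)\) is a Shimura datum and that there is an \(\bM_W(\Af_k)\)-equivariant isomorphism
\[ \varphi_W \colon \sigma \Sh(\bM_W, X_W) \longrightarrow \Sh(\bM'_W, X'_W) \quad \text{with} \quad \varphi_W(\sigma[h,1]) = [h',1]. \]

We check that \((k,v',\bG')\) is admissible. Let \(\xi \in k^\times / N(K^\times) = H^1(k,\bT)\) be the class of the torsor. At a real place, the twist is trivial if \(\xi > 0\), and it is given by the cocycle \(\mu(-1)\) if \(\xi < 0\). For a line \(W\), twisting by \(\mu(-1)\) interchanges \(\SU(2)\) and \(\SU(1,1)\). The derived group of \(\bM_W\) is noncompact exactly at \(v\). The derived group of \(\bM'_W\) is noncompact exactly at \(v'\), because \(h'(i)\) induces a Cartan involution. Hence \(\xi\) is negative exactly at \(v\) and \(v'\).

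So at \(v\), the group \(\bG'\) is the twist of \(G\) by a Cartan involution, which is compact. At \(v'\), it is the twist of the compact form by \(\mu(-1)\), which is \(G\). The torsor is trivial over \(K\), and we identify \(\bG'\) with \(\bG\) over \(K\) accordingly. Then \(\bG'\), \(\sigma \circ \tau\), and \(\bB\) satisfy~(\(\ast\)). The set \(\mathcal{W}\) is unchanged. As \(\bT\) normalizes \(\bP_W\) and \(\overline{\bP_W}\), the subgroup of \(\bG'\) attached to \(W\) is the twist \(\bM'_W\). Thus Theorem~\ref{thm:presentation} presents \(\bG'(k)\) in terms of \(\bL(k)\) and the groups \(\bM'_W(k)\).

It remains to transport finite actions from \(\Gamma\) to \(\Gamma'\). Set
\[ \Omega = \bG(\Af_k)/C = \bG'(\Af_k)/C, \qquad Y_W = \bM_W(k) \backslash (X_W \times \Omega), \]
and define \(Y'_W\) likewise. The action of \(\bM_W(k)\) on \(X_W \times \Omega\) is properly discontinuous, and it is free because \(C\) is small. Decomposing \(\Omega\) into \(\bM_W(\Af_k)\)-orbits exhibits \(Y_W\) as a disjoint union of Shimura varieties of finite level. So \(\varphi_W\) induces an isomorphism
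\[ \varphi_W \colon \sigma Y_W \longrightarrow Y'_W \quad \text{with} \quad \varphi_W(\sigma[h,\omega]) = [h',\omega] \text{ for all } \omega \in \Omega. \]

Let \(g \in \bL(k)\) and \(gW_1 \subset W_2\). Conjugation by \(g\) is a morphism of Shimura data which fixes \(h\). It gives an algebraic map
\[ i_g \colon Y_{W_1} \longrightarrow Y_{W_2}, \qquad [x,\omega] \longmapsto [gxg^{-1}, g\omega], \]
and in the same way a map \(i'_g \colon Y'_{W_1} \to Y'_{W_2}\). By real approximation, the points \([h,\omega]\) are Zariski dense in every component of \(Y_{W_1}\). Evaluating at these points shows
\begin{equation} \label{eq:functorial}
\varphi_{W_2} \circ \sigma i_g = i'_g \circ \varphi_{W_1}.
\end{equation}

By a \emph{bundle} we mean a map of sets \(E \to \Omega\) with finite fibers \(E_\omega\). For a subgroup \(H \le \bG(\Af_k)\), an \emph{\(H\)-structure} on the bundle is an action of \(H\) on \(E\) for which this map is equivariant. An \(\bM_W(k)\)-structure \(\rho\) defines a covering
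\[ Y_W(\rho) = \bM_W(k) \backslash (X_W \times E) \longrightarrow Y_W, \]
and \(\varepsilon \mapsto [h,\varepsilon]\) identifies \(E_\omega\) with the fiber over \([h,\omega]\). Since \(X_W\) is contractible, this is an equivalence between bundles with an \(\bM_W(k)\)-structure and coverings of \(Y_W\) with finite fibers.

By the Riemann existence theorem, such coverings and the maps between them are algebraic, so we can conjugate them by \(\sigma\). Hence there is a unique \(\bM'_W(k)\)-structure \(\rho'\) \emph{on the same bundle} \(E\) which admits an isomorphism
\begin{equation} \label{eq:transport}
\sigma Y_W(\rho) \longrightarrow Y'_W(\rho') \quad \text{over } \varphi_W \text{ with} \quad \sigma[h,\varepsilon] \longmapsto [h',\varepsilon] \text{ for all } \varepsilon \in E.
\end{equation}
The assignment \(\rho \mapsto \rho'\) is a bijection, as one sees by using \(\sigma^{-1}\). It has two further properties.
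\begin{enumerate}[label=(\alph*),leftmargin=8mm]
\item The actions \(\rho\) and \(\rho'\) agree on \(\bM_W(k) \cap \bL(k) = \bM'_W(k) \cap \bL(k)\).
\item Let \(g \in \bL(k)\) and \(gW_1 \subset W_2\). Let \(\rho_j\) be an \(\bM_{W_j}(k)\)-structure on \(E_j\), and let \(\theta \colon E_1 \to E_2\) cover \(g \colon \Omega \to \Omega\). Then
\[ \theta \circ \rho_1(m) = \rho_2(gmg^{-1}) \circ \theta \quad \text{for all } m \in \bM_{W_1}(k) \]
if and only if the same holds for \(\rho'_1\), \(\rho'_2\), and all \(m \in \bM'_{W_1}(k)\).
\end{enumerate}

To see (a), note that an element \(m\) of this group fixes \(h\) and \(h'\). Thus \([h,\rho(m)\varepsilon] = [h,\varepsilon]\), and \eqref{eq:transport} gives
\[ [h',\rho(m)\varepsilon] = [h',\varepsilon] = [h',\rho'(m)\varepsilon]. \]
As \(\rho(m)\varepsilon\) and \(\rho'(m)\varepsilon\) lie in the same fiber of \(E\), they are equal.

To see (b), note that the displayed condition holds if and only if there is a continuous map \(Y_{W_1}(\rho_1) \to Y_{W_2}(\rho_2)\) over \(i_g\) with \([h,\varepsilon] \mapsto [h,\theta \varepsilon]\). Indeed, such a map lifts to an equivariant map \(X_{W_1} \times E_1 \to X_{W_2} \times E_2\), and the lift is \((x,\varepsilon) \mapsto (gxg^{-1}, \theta\varepsilon)\) because \(X_{W_1}\) is connected. Such a map is algebraic. By \eqref{eq:functorial} and \eqref{eq:transport}, it exists if and only if its primed counterpart exists.

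By Theorem~\ref{thm:presentation}, a \(\bG(k)\)-structure on \(E\) is the same as an \(\bL(k)\)-structure \(\rho_L\) together with \(\bM_W(k)\)-structures \(\rho_W\) satisfying (R1) and (R2). We keep \(\rho_L\) and replace each \(\rho_W\) by \(\rho'_W\). Property (a) shows that this respects (R1). Property (b) with \(\theta = \rho_L(g)\) shows that it respects (R2). Theorem~\ref{thm:presentation} for \(\bG'\) now yields a bijection between the \(\bG(k)\)-structures and the \(\bG'(k)\)-structures on \(E\). By (b) with \(g = 1\), a map of bundles is \(\bG(k)\)-equivariant if and only if it is equivariant for the corresponding \(\bG'(k)\)-structures.

By strong approximation~\cite[Theorem~7.12]{PlatonovRapinchuk}, both \(\bG(k)\) and \(\bG'(k)\) act transitively on \(\Omega\). The stabilizers of the base point are \(\Gamma\) and \(\Gamma'\). Passing to the fiber over the base point, we get an equivalence between the categories of finite \(\Gamma\)-sets and finite \(\Gamma'\)-sets which commutes with the forgetful functors. The automorphism groups of these functors are the profinite completions. Hence \(\widehat{\Gamma} \cong \widehat{\Gamma'}\).

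Finally, let \(C_1 \le C\) be open and normal, and let \(E = \bG(\Af_k)/C_1\). The map \(\varphi_W\) at level \(C_1\) is an isomorphism as in~\eqref{eq:transport} for the actions by left translation. So the actions of \(\widehat{\Gamma}\) and \(\widehat{\Gamma'}\) on \(C/C_1\) correspond to each other, and the isomorphism commutes with the projections to \(C\). \qed

\section{Proof of Theorem~\ref{thm:presentation}} \label{sec:presentation}

We regard \(K\) as a dense subfield of \(\C\) by means of \(\tau\), and we write \(G = \bG(k_v)\). Signs of \(f\) refer to this place. We will construct a simply connected complex on which \(\bG(k)\) acts and read off the presentation.

Let \(Z\) be the connected component of \(\C e\) in the space of negative complex points. If \(\C x\) is a point with \(f(x,x) \neq 0\), then its stabilizer is opposite to the complex conjugate parabolic subgroup, so its \(G\)-orbit is open. As \(G\) is connected, it follows that \(Z = G/\bL(k_v)\).

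The group \(G\) is simply connected, because it retracts to \(\Sp(n) \times \Sp(1)\) or to \(\operatorname{Spin}(9)\). The group \(\bL(k_v)\) is connected, being the centralizer of a torus in this compact group. So \(Z\) is simply connected. Let \(\cO\) be the open subset of the complex flag manifold consisting of the chambers whose point lies in \(Z\). It fibers over \(Z\), and the fiber is the flag manifold of \(\bL\). Hence \(\cO\) is connected and simply connected, too.

Call a point \(Kx\) \emph{good} if it lies in \(Z\) and \(f(x,x) \in a \cdot N(K^\times)\).

\begin{lemma} \label{lem:dense}
Let \(N \subset V \otimes \C\) be a subspace all of whose one-dimensional subspaces are points, and suppose that one of them lies in \(Z\). Then the negative points of \(N\) form a connected subset \(N^-\) of \(Z\). If \(N\) is defined over \(K\) and \(\dim N \ge 2\), then the good points are dense in \(N^-\).
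\end{lemma}

\begin{proof}
Diagonalizing \(f|_N\) shows that \(N^-\) deformation retracts to a complex projective space. This gives the first claim. For the second, \(x \mapsto f(x,x)\) is a quadratic form over \(k\) in at least four variables. It is nondegenerate because it is definite at the compact places. It represents \(a\) at all real places, and it is universal at all finite places. By Hasse--Minkowski, the quadric \(f(x,x) = a\) has a \(k\)-point. Its \(k\)-points are then dense in its \(k_v\)-points.
\end{proof}

Let \(\cX\) be the two-dimensional simplicial complex whose vertices are the good points, where two or three vertices span a simplex if they lie in a common plane. We allow edge paths to repeat vertices. Our aim is to show that \(\cX\) is connected and simply connected.

The Levi subgroup with simple roots \(\alpha, \beta, \gamma\) generates from \(e\) the standard module of \(\SL_4\) or of \(\Sp_6\). Let \(\Sigma\) be a \(\bG(K)\)-translate of this module. All one-dimensional subspaces of \(\Sigma\) are points. In the first case, all its two- and three-dimensional subspaces are lines and planes. In the second case, this is true for the subspaces which are isotropic for the symplectic form. We write \(\perp\) for orthogonality with respect to that form.

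\begin{lemma} \label{lem:quadrangle}
In the symplectic case, every closed path \(x_1 \perp x_2 \perp x_3 \perp x_4 \perp x_1\) of good points in \(\Sigma\) is null-homotopic in \(\cX\).
\end{lemma}

\begin{proof}
If \(x_1 \perp x_3\), then two triangles fill the path. Otherwise \(N = (x_1 + x_3)^\perp\) is a nondegenerate symplectic space of dimension four which contains \(x_2\) and \(x_4\). Call two good points of \(N\) equivalent if they are joined by a chain of good points of \(N\) in which consecutive members are orthogonal. It suffices to show that \(x_2\) and \(x_4\) are equivalent, for each step of a chain spans a simplex with \(x_1\) and a simplex with \(x_3\).

Let \(u \in N^-\) be a complex point. Choose \(u' \in N^-\) with \(u' \neq u\) and \(u' \perp u\). The orthogonal complement of \(u + u'\) in \(N \otimes \C\) is \(u + u'\) itself, so it contains negative points. This is an open condition. Hence for all good points \(y, y' \subset N\) sufficiently close to \(u, u'\), the two-dimensional \(K\)-space \((y+y')^\perp \cap N\) has negative complex points. By Lemma~\ref{lem:dense}, it contains a good point, so \(y\) is equivalent to \(y'\). Fixing \(y'\), we see that all good points of \(N\) near \(u\) are equivalent. Since \(N^-\) is connected and the good points are dense in it, there is only one equivalence class.
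\end{proof}

By a \emph{gallery} we mean a sequence of \(K\)-rational chambers in \(\cO\) in which consecutive members lie in a common panel. For each \(K\)-chamber \(c \in \cO\), Lemma~\ref{lem:dense} lets us choose a good point \(x(c)\) on the line of \(c\). We let the choice depend only on the point and the line of \(c\), and we take the point of \(c\) whenever it is good. The chambers of a panel share their line or their plane. Therefore
\begin{equation} \label{eq:panel}
\text{for } c \text{ in a given panel, all the points } x(c) \text{ lie in one plane.}
\end{equation}
So every gallery defines an edge path in \(\cX\). Call a closed gallery \emph{trivial} if this path is null-homotopic.

\begin{lemma} \label{lem:braid}
A closed gallery which runs once around an apartment of a rank two residue is trivial.
\end{lemma}

\begin{proof}
If the type of the residue does not contain \(\gamma\), its chambers share their plane. If it does not contain \(\beta\), they share their line. In both cases the path lies in one plane and is null-homotopic. If the type is \(\{\beta,\gamma\}\), the chambers share their point, and their lines lie in one space \(\Sigma\) as above. For \(\SL_4\), any three points of \(\Sigma\) lie in a plane, so the path is null-homotopic. For \(\Sp_6\), the apartment has four lines, and consecutive ones lie in a common plane. So Lemma~\ref{lem:quadrangle} applies.
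\end{proof}

For opposite chambers \(c\) and \(z\), let \(A(c,z)\) be the set of chambers of the apartment which they span. The next lemma keeps such apartments inside \(\cO\).

\begin{lemma} \label{lem:local}
Let \(U\) be a neighborhood of a complex chamber \(c_*\), and let \(r \ge 1\). Then \(c_*\) has a neighborhood \(U'\) with the following property. For any \(K\)-chambers \(c_1, \ldots, c_r \in U'\), there is a \(K\)-chamber \(z\) opposite to all of them such that \(A(c_i,z) \subset U\) for all \(i\).
\end{lemma}

\begin{proof}
Choose a \(K\)-chamber \(b\) opposite to \(c_*\). Let \(\cN\) be the open cell of complex chambers opposite to \(b\), and let \(D \subset \cN\) be a compact neighborhood of a \(K\)-chamber \(b_0\). We first find a compact set \(D' \subset \cN\) such that the property holds with \(D\) and \(D'\) in place of \(U'\) and \(U\).

The set \(A(c,z)\) consists of one chamber \(\pi_w(c,z)\) in each relative position \(w\) to \(c\), and \(\pi_w\) is a morphism on the variety of opposite pairs. For fixed \(c \in \cN\), it maps the chambers opposite to \(c\) onto a Bruhat cell whose closure contains \(c\). This cell therefore meets \(\cN\). So the chambers \(z\) opposite to \(c\) with \(A(c,z) \subset \cN\) form a nonempty Zariski open set. Consequently, for every tuple in \(D^r\) there is a \(K\)-chamber \(z\) which has this property for all members of the tuple. The same \(z\) works on a compact neighborhood of the tuple, and there the apartments stay in a compact subset of \(\cN\). Finitely many such neighborhoods cover \(D^r\), which gives \(D'\).

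The unipotent radical of the stabilizer of \(b\) acts simply transitively on \(\cN\), and its \(K\)-points are dense in it. The \(K\)-split torus fixing \(b\) and \(b_0\) has \(K\)-points which contract \(\cN\) towards \(b_0\). Contracting and then translating, we find \(g \in \bG(K)\) such that \(gD\) is a neighborhood of \(c_*\) and \(gD' \subset U\). Take \(U' = gD\).
\end{proof}

Let \(\nu\) be the length of the longest element of the Weyl group. Lemma~\ref{lem:local} has two consequences for each \(c_* \in \cO\).
\begin{enumerate}[label=(\Alph*),leftmargin=9mm]
\item Given a neighborhood \(U \subset \cO\) of \(c_*\), any two \(K\)-chambers sufficiently close to \(c_*\) are joined by a gallery in \(U\) of length at most \(2\nu\).
\item All closed galleries of length at most \(6\nu\) in a sufficiently small neighborhood of \(c_*\) are trivial.
\end{enumerate}

For (A), take \(r = 2\) and pass through \(z\). For (B), take \(U = \cO\) and choose \(z\) for the chambers \(c_i\) of the closed gallery. The minimal galleries from \(c_i\) to \(z\) lie in \(A(c_i,z)\), and any two are related by braid moves. By Lemma~\ref{lem:braid}, they define a single homotopy class \(\eta_i\) of paths in \(\cX\). Suppose \(c_i \neq c_{i+1}\), and let \(d\) be the projection of \(z\) to their common panel. Then \(\eta_i\) and \(\eta_{i+1}\) are represented by galleries which first move to \(d\) and coincide from there on. By~\eqref{eq:panel}, the step from \(x(c_i)\) to \(x(c_{i+1})\) followed by \(\eta_{i+1}\) is homotopic to \(\eta_i\). Going around the closed gallery proves (B).

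By (A) and the connectedness of \(\cO\), any two \(K\)-chambers in \(\cO\) are joined by a gallery. Every vertex of \(\cX\) is of the form \(x(c)\), so \(\cX\) is connected. Moreover, every closed edge path in \(\cX\) comes from a closed gallery, up to repetitions. Indeed, an edge is realized by two chambers in a panel of type \(\alpha\), and any two \(K\)-chambers through a good point are joined by a gallery of chambers through that point.

We show that every closed gallery is trivial. A complex panel which meets \(\cO\) meets it either in a whole projective line or, in type \(\alpha\), in the disk of negative points of a line. So we can join consecutive chambers of the gallery by arcs in their panels within \(\cO\). The resulting loop bounds a singular disk in \(\cO\), with compact image \(Q\).

Fix a metric on the flag manifold. By (B), there is \(\epsilon > 0\) such that every closed gallery of length at most \(6\nu\) in an \(\epsilon\)-ball centered in \(Q\) is trivial. By (A), there is \(0 < \delta < \epsilon/2\) such that any two \(K\)-chambers in a \(\delta\)-ball centered in \(Q\) are joined by a gallery of length at most \(2\nu\) in the concentric \(\epsilon/2\)-ball.

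Triangulate the disk so that the original chambers occur as boundary vertices and each triangle has an image of diameter less than \(\delta/2\). Move the image of each new vertex by less than \(\delta/2\) to a \(K\)-chamber in \(\cO\), keeping boundary vertices in their panels. To a boundary edge we assign the step in its panel. To an interior edge we assign a gallery of length at most \(2\nu\) as above. The closed gallery around each triangle then lies in an \(\epsilon\)-ball centered in \(Q\), so it is trivial. Hence the boundary gallery is trivial. It arises from the given gallery by subdividing steps within panels, which by~\eqref{eq:panel} does not change the homotopy class. We conclude that \(\cX\) is simply connected.

It remains to derive the presentation, which is the usual covering argument. Let \(\widetilde{G}\) be the group defined by (R1) and (R2), with its canonical map to \(\bG(k)\). The groups \(\bL(k)\) and \(\bM_W(k)\) embed into \(\widetilde{G}\), because they embed into \(\bG(k)\).

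Write \(y_0 = Ke\), and let \(y\) be a neighbor of \(y_0\) in \(\cX\). By Witt's theorem, \(\SU(W,f)(k)\) is transitive on the vectors of norm \(a\) in \(W\), for every \(W \in \mathcal{W}\). So there is \(m_y \in \bM_{y_0+y}(k)\) with \(m_y y_0 = y\), and we set
\[ \widetilde{y} = m_y \bL(k) \in \widetilde{G}/\bL(k). \]
The relations (R1) and (R2) with \(g=1\) show that
\begin{equation} \label{eq:lift}
m\bL(k) = \widetilde{y} \quad \text{whenever } W \in \mathcal{W},\ m \in \bM_W(k), \text{ and } m y_0 = y.
\end{equation}

Define a graph on \(\widetilde{G}/\bL(k)\) by joining \(g\bL(k)\) to all the cosets \(g\widetilde{y}\). This is well defined because (R2) shows that \(\bL(k)\) permutes the cosets \(\widetilde{y}\). The relation is symmetric by~\eqref{eq:lift} applied to \(m_y^{-1}\). The graph is connected, since each generator of \(\widetilde{G}\) fixes the base vertex or moves it to a neighbor. The map \(g\bL(k) \mapsto g y_0\) is bijective on the neighbors of each vertex, so it is a covering of the one-skeleton of \(\cX\).

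Let \(y_0, y_1, y_2\) be a triangle, lying in the plane \(W\). Then \(m_{y_1}^{-1} m_{y_2} \in \bM_W(k)\), so \eqref{eq:lift} shows that \(\widetilde{y}_1\) and \(\widetilde{y}_2\) are joined by an edge. By homogeneity, all lifts of triangles are closed. As \(\cX\) is simply connected, the covering is a bijection from \(\widetilde{G}/\bL(k)\) to the set of good points. The stabilizer of \(y_0\) in \(\bG(k)\) is \(\bL(k)\), so \(\widetilde{G} \to \bG(k)\) is an isomorphism. \qed

\end{document}
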